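\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cla}{\mathcal{A}}
\newcommand{\clb}{\mathcal{B}}
\newcommand{\cld}{\mathcal{D}}
\newcommand{\cll}{\mathcal{L}}
\newcommand{\clt}{\mathcal{T}}

\title{Non-Gibbsian Stationary Distributions for Stochastic Ising Models\\ with a Homogeneous Surface Interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Holley and Stroock proved that in dimensions one and two every stationary distribution of a finite range stochastic Ising model is a Gibbs measure. Whether this holds in higher dimensions is a long standing question. We show that it fails in all sufficiently high dimensions $d$, even for interactions that are translation invariant in $d-1$ of the $d$ directions. In our example the spins take two values, the dynamics is the heat bath dynamics, and outside a slab of finite thickness the interaction is a homogeneous nearest neighbor ferromagnetic interaction in two coordinate directions. The model has a stationary distribution under which a local circle valued observable rotates at a positive speed, although detailed balance holds at every site. This distribution is a limit of stationary laws of finite chains that are driven only far from the origin. The proof combines a monotone coupling, which shows that the bulk phases retain an arbitrary prescribed pattern, with entropy production estimates for a network that this pattern creates on the surface.

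\medskip
\noindent\emph{Key words:} Stochastic Ising Models, Glauber Dynamics, Invariant Measures, Gibbs Measures, Entropy Production.

\noindent\emph{MSC:} Primary: 60K35; Secondary: 82C20, 82B20.
\end{abstract}

\section{Introduction}\label{sec:intro}

Stochastic Ising models were introduced by Glauber \cite{Gl} to describe how a magnet in contact with a heat bath approaches equilibrium. Their rates satisfy detailed balance, and so every Gibbs measure is stationary. A basic question is whether there can be other stationary distributions. Holley \cite{Ho} showed that, for translation invariant interactions, every \emph{translation invariant} stationary distribution is a Gibbs measure; see \cite{HiSh,Ku} for extensions. Holley and Stroock \cite{HoSt} proved that in dimensions one and two no invariance is needed, either of the measure or of the interaction (see also \cite[Chapter IV]{Li}). Fritz \cite{Fr} obtained the corresponding results for gradient diffusions. Jahnel and K\"oppl \cite{JaKo} extended the Holley--Stroock theorem to time periodic laws, and wrote that they expect a similar result when $d\ge3$. A recent summary of what is known can be found in \cite{BDV}. We are not aware of an earlier counterexample on $\ZZ^d$, even with site dependent interactions.

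The goal of this work is to show that the theorem fails in high dimensions, and that it fails for a model in which no site is singled out. Our interaction is invariant under all translations parallel to a hyperplane, and it is an ordinary ferromagnetic interaction away from that hyperplane. We begin with a precise description of the setting.

Let $\Omega=\{-1,1\}^{\ZZ^d}$, and write $\sigma^s$ for the configuration $\sigma$ with the spin at $s$ reversed. A \emph{finite range interaction} is a formal sum $H$ of uniformly bounded functions on $\Omega$, each depending on a set of spins of bounded diameter, with a bounded number of terms involving any given spin. The associated \emph{stochastic Ising model} (with heat bath rates) is the Feller process whose generator acts on local functions by
\[
\cll g(\sigma)=\sum_{s}c(s,\sigma)\,[g(\sigma^s)-g(\sigma)],\qquad c(s,\sigma)=\frac{1}{1+e^{H(\sigma^s)-H(\sigma)}} .
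\]
The rates have finite range and are bounded away from zero. A probability measure $\nu$ is stationary if and only if
\begin{equation}\label{eq:stat}
\nu(\cll g)=0\quad\text{for every local } g
\end{equation}
(see \cite[Chapter I]{Li}). A probability measure $\mu$ is a Gibbs measure for $H$ if and only if
\begin{equation}\label{eq:gibbs}
\int c(s,\sigma)\,[g(\sigma^s)-g(\sigma)]\,\mu(d\sigma)=0\quad\text{for every $s$ and every local } g .
\end{equation}

We will detect a failure of \eqref{eq:gibbs} through rotation. For a function $\varphi$ with values in $\RR/\ZZ$, let $D\varphi(\sigma,\sigma')$ be the representative of $\varphi(\sigma')-\varphi(\sigma)$ in $(-\frac12,\frac12)$, with the value $0$ if this difference is $\frac12$. If $\varphi$ is local, its angular velocity is the local function
\[
\omega_\varphi(\sigma)=\sum_s c(s,\sigma)\,D\varphi(\sigma,\sigma^s).
\]
Since $D\varphi$ is antisymmetric, \eqref{eq:gibbs} with $g(\sigma)=D\varphi(\sigma,\sigma^s)$ gives
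\begin{equation}\label{eq:norot}
\mu(\omega_\varphi)=0\quad\text{for every Gibbs measure }\mu .
\end{equation}

The following notation will be used. For $t\in\ZZ_q=\ZZ/q\ZZ$, $|t|$ is the distance from $t$ to $0$ on the cycle. The cardinality of a set $C$ is $|C|$. Distances between lattice points are $\ell^\infty$ distances, and a set of lattice points is \emph{connected} if it is connected by steps of $\ell^\infty$ length one. The oscillation of a function is its maximum minus its minimum.

\subsection{The Model and Main Results}

Fix the constants
\begin{equation}\label{eq:const}
\eta=10^{-4},\quad \gamma=10^{-3},\quad K=16/\eta^2,\quad m=34K/\gamma,\quad q=2^r\ge 36K^2/\gamma^2 ,
\end{equation}
with $r$ an integer. Let $k\ge 2m+2$ and $d=k+2$, and write sites of $\ZZ^d$ as $(u,v,z)\in\ZZ^k\times\ZZ\times\ZZ$. For each $(u,v)$, read the $3r$ spins with $-3r\le z\le-1$ as the binary digits of three elements $h_1(u,v),h_2(u,v),h_3(u,v)$ of $\ZZ_q$. The index $i$ of $h_i$ is called its \emph{species}.

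Let $w(t)=(|t|-q/4)^+$. Let $W_0,\dots,W_{T-1}$ be a list of the following functions of a field $h=(h_1,h_2,h_3)$ on $\{-1,0,1\}^k$, where $i\in\{1,2,3\}$ and $y,y',y''$ range over $\{-1,0,1\}^k$:
\begin{equation}\label{eq:types}
K|h_i(y)-h_i(y')|,\qquad w\big(h_i(y)-h_i(y')\big),\qquad w\big(h_1(y)+h_2(y')+h_3(y'')\big).
\end{equation}
We call these \emph{bond}, \emph{spring} and \emph{sum} terms. They take values in $[0,Kq/2]$. They are unchanged when a constant vector $(g_1,g_2,g_3)\in\ZZ_q^3$ with $g_1+g_2+g_3=0$ is added to $h$; such a vector will be called \emph{neutral}. Let $\iota(x)=(Tx_1,x_2,\dots,x_k)$. For $J>0$ define
\begin{equation}\label{eq:H}
H(\sigma)=-J\sum_{\{s,s'\}}\sigma(s)\sigma(s')+\sum_{u,v}\sum_{j=0}^{T-1}1_{\{\sigma(u+je_1,v,0)=1\}}\,W_j\big(h(u+\iota(\cdot),v)\big).
\end{equation}
The first sum is over nearest neighbor pairs that have the same $u$ and lie outside $\{-3r\le z\le-1\}$. Thus $H$ is a finite range interaction which is invariant under translations by $\ZZ^{d-1}\times\{0\}$. Outside the slab $\{-3r\le z\le0\}$ it is the nearest neighbor ferromagnetic interaction in the last two coordinate directions. The following is our main result.

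\begin{theorem}\label{thm:main}
For every $d\ge 2m+4$ and all sufficiently large $J$, the stochastic Ising model with interaction \eqref{eq:H} has a stationary distribution which is not a Gibbs measure for $H$.
\end{theorem}

The region $z<-3r$ does not interact with the rest of the lattice. The theorem can therefore also be read as a statement about a homogeneous half-space with a homogeneous surface interaction. The irreversibility is visible along a single trajectory.

\begin{theorem}\label{thm:rot}
In the setting of Theorem \ref{thm:main} there are a local function $\varphi:\Omega\to\RR/\ZZ$, a constant $\bar\omega>0$ and a stationary version $(\sigma_t)$ of the process such that
\[
\frac1t\sum_{0<t'\le t}D\varphi(\sigma_{t'-},\sigma_{t'})\to\bar\omega\quad\text{a.s., as } t\to\infty .
\]
\end{theorem}

The bound on $d$ is enormous, and we have not tried to optimize it. Our results do not cover interactions that are invariant under all of $\ZZ^d$. For these, and in particular for the isotropic nearest neighbor model, we do not settle the question. The proof of Lemma \ref{lem:clean} uses in an essential way that the second sum in \eqref{eq:H} acts only on the edge of each ferromagnetic half-plane.

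The proof has two ingredients. The first is that, for each $u$, the half-plane $\{u\}\times\ZZ\times\ZZ_{\ge0}$ is a low temperature Ising model whose phase can be chosen freely, and that it keeps this phase whatever happens in the slab. Through these phases we can switch on any chosen collection of the terms \eqref{eq:types}, up to a small density of errors. Storing a pattern in a stack of planar Ising models is a well known device in equilibrium; see \cite{EMZ} and \cite[Section 19]{Ga}.

The second ingredient is the pattern itself, which resembles a mechanical transmission. It is a tree of nearly rigid cells, each of which can rotate in $\ZZ_q$. At some branch points the torques of the outer branches add, and at others their speeds add. We truncate the tree and apply a very small torque at each leaf. Cells occasionally slip against each other, but we show that the power lost in this way is less than the entropy production. Consequently the root rotates, at a speed which is bounded below uniformly in the truncation. The limit is then identified through \eqref{eq:stat}. The possibility that energy arriving from infinity sustains motion in a gradient system when $d\ge3$ is discussed, for partial differential equations, by Gallay and Slijep\v{c}evi\'c \cite{GaSl}. Our other tools are the entropy production formula for Markov chains \cite{Sc}, canonical paths and cutwidth \cite{JeSi,BKMP}, and the use of flows of finite energy to bound a resistance \cite{Ly}.

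The rest of the paper is arranged as follows. Section \ref{sec:constr} constructs the pattern and the driven finite chains. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}: Section \ref{sec:stab} controls the errors in the pattern, Section \ref{sec:cell} gives estimates for a single cell, Section \ref{sec:ent} compares the losses with the entropy production, and Section \ref{sec:limit} passes to the limit. Theorem \ref{thm:rot} is proved in Section \ref{sec:rot}. An elementary lemma is deferred to the Appendix.

\section{Construction of the Approximating Chains}\label{sec:constr}

For $x\in\ZZ^k$ we write $h_i(x)$ for $h_i(\iota(x),0)$, and call these the \emph{working variables} at the site $x$. The only terms of \eqref{eq:H} that contain working variables are
\[
1_{\{\sigma(\iota(x)+je_1,0,0)=1\}}\,W_j\big(h(x+\cdot)\big),\qquad x\in\ZZ^k,\ 0\le j<T .
\]
We say that this term is \emph{based} at $x$, and that $\sigma(\iota(x)+je_1,0,0)$ is its \emph{switch}. Each half-plane contains exactly one switch.

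\subsection{The blueprint}

The construction depends on a parameter $P_0$. It is chosen after $k$ and $J$, and will be taken sufficiently large without further mention. The symbol $\kappa$ denotes constants that may depend on $k$, $J$ and the constants in \eqref{eq:const}, but on nothing else.

Let $\lambda=1+\gamma/(4K)$ and $P_n=\lambda^nP_0$. Let $M_n$ be the power of two with $P_n\le qM_n<2P_n$, so that $M_{n+1}\in\{M_n,2M_n\}$. Set
\[
G_n=\lceil e^{\gamma P_n}\rceil,\qquad A_n=G_n\lceil e^{10\gamma(P_{n+1}-P_n)}\rceil,\qquad \delta=e^{-4KP_0},
\]
\[
N_n=\prod_{j<n}G_jA_j,\qquad p_n=\prod_{j<n}A_j^{-1},\qquad \delta_n=\delta\prod_{j<n}G_j^{-1},\qquad Z_n=\prod_{j<n}\frac{A_j}{G_j}.
\]
Since $\gamma\sum_{j<n}P_j=4K(P_n-P_0)$ and $G_nA_n\le8e^{3\gamma P_n}\le e^{4\gamma P_n}$, we have
\begin{equation}\label{eq:sizes}
\delta_n\le e^{-4KP_n},\qquad N_{n+1}\le e^{17KP_n}.
\end{equation}
Also,
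\begin{equation}\label{eq:Z}
N_np_n^2=Z_n^{-1},\qquad N_n\delta_n^2=\delta^2Z_n,\qquad 1\le Z_ne^{-10\gamma(P_n-P_0)}\le2^n .
\end{equation}

\paragraph{The tree.} A \emph{unit} of stage $n$ is the following finite binary tree. It starts with a chain of $G_n-1$ vertices called \emph{forks}. Each fork but the last has one outgoing edge to the next fork and one other outgoing edge, called a \emph{tooth}. The last fork has two teeth. Each tooth leads into a binary tree with $A_n$ outgoing edges, whose $A_n-1$ vertices are called \emph{adders}. Thus the unit has $G_nA_n$ outputs.

Start from a root vertex with one edge leading to a unit of stage $0$, and attach a unit of stage $n+1$ to each output of each unit of stage $n$. The root has stage $0$, and an edge has the stage of its parent vertex. There are $N_n$ units, at most $N_{n+1}$ vertices and at most $2N_{n+1}$ edges of stage $n$.

Give the root edge the \emph{torque} $\delta$. In a unit of stage $n$, give the teeth and all edges beyond them the torque $\delta_{n+1}$, and give an edge between two forks the sum of the torques of the teeth that follow it. Then the incoming torque at a fork is the sum of the two outgoing ones, the three torques at an adder are equal, and all torques of stage $n$ are at most $\delta_n$.

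Each edge also gets a species and a sign. The root edge has species $1$ and sign $+1$. At a fork both are passed on to the outgoing edges. At an adder the sign is reversed, and the outgoing edges get the two species that differ from the incoming one.

\paragraph{The embedding.} Let $X_n=M_n\lceil e^{\gamma P_n/2}\rceil$, so that $X_{n+1}\ge4X_n$. By \eqref{eq:sizes} and the choice of $m$, we can give the vertices of stage $n$ distinct addresses in $M_n\ZZ^m\cap[X_n,2X_n]^m$. Place the vertex with address $\alpha$ at $(\alpha,\alpha,0)\in\ZZ^m\times\ZZ^m\times\ZZ$. If it has stage $n$ and has a child with address $\alpha'$, join the two by the route
\[
(\alpha,\alpha,0)\to(\alpha,\alpha,\pm M_n)\to(\alpha,\alpha',\pm M_n)\to(\alpha,\alpha',0)\to(\alpha',\alpha',0).
\]
Each arrow is a shortest path in the grid $M_n\ZZ^{2m+1}$, and two children use opposite signs. Where the last coordinate of a route is nonzero, its sign and the first block of coordinates determine the route. Where it is zero, the second block determines the route, except at the starting point. So the routes are simple curves that meet only at common endpoints.

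Each grid edge of a route of stage $n$ defines a \emph{cell} of stage $n$ and \emph{scale} $M=M_n$. This is the rectangle
\[
V=\{\text{the $M-1$ interior lattice points of the grid edge}\}\times\{0,\dots,M-1\}\subset\ZZ^{2m+2}\subset\ZZ^k .
\]
We call the last of these $2m+2$ coordinates the \emph{height}. The $M$ sites over one point of the grid edge form a \emph{line} of $V$. The two endpoints of the grid edge are the \emph{joints} of $V$, and $\partial V$ is the set of sites on the four sides of the rectangle. A cell inherits the torque $t(V)$, the sign $s(V)$ and the species $i$ of its route. Its \emph{cell variables} are the $h_i(x)$, $x\in V$. Working variables that are not cell variables are called \emph{spare}.

\begin{lemma}\label{lem:geom}
Each route has at least four cells, and the number of cells of stage $n$ is at most $2N_{n+1}e^{\gamma P_n}\le16N_ne^{4\gamma P_n}$. The distance between two cells with no common joint is at least half the larger of their scales.
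\end{lemma}

\begin{proof}
A route of stage $n$ has at least $4$ and at most $2+4mX_{n+1}/M_n\le e^{\gamma P_n}$ grid edges. Consider cells of stages $n\le n'$ with no common joint. If $n'\le n+1$, their grid edges are disjoint unions of edges of $M_n\ZZ^{2m+1}$, so the distance is at least $M_n\ge M_{n'}/2$. Suppose that $n'\ge n+2$. On a route of stage $n$ the first coordinate lies in $[X_n,2X_{n+1}]$, and so the distance is at least $X_{n'}/2$.
\end{proof}

\paragraph{The terms.} The \emph{blueprint} contains a bond term for each pair of nearest neighbor cell variables in each cell. It also contains \emph{links}, which connect the \emph{inner} cell at a joint (the one closer to the root) to the \emph{outer} cells there.
\begin{itemize}
\item At a joint in the interior of a route there is one spring link between the two cells.
\item At a fork there are two spring links, each between the inner cell and one outer cell.
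\item At an adder there is one sum link between the three cells.
\end{itemize}
A link consists of one spring or sum term for each height common to its cells. This term is applied to the cell variables of that height which are adjacent to the joint. We assign to each term of the blueprint a base point and an index $j$, and hence a switch.

A cell belongs to at most three links. A cell which is not the last one of its route belongs to at most two.

\subsection{The driven chains}

Fix $R\ge1$ and keep only the cells of stages at most $R$, with the terms among them. From now on the word blueprint refers to this finite collection. At the free end of each output route of stage $R$ add an extra variable $\vartheta\in\ZZ_q$, called a \emph{rotor}. Attach it by a spring link with energy $\sum_xw(h_i(x)-\vartheta)$, where $x$ runs over the last line of the route and $i$ is its species. The rotor is the outer member of this link. It has the sign $s$ and the torque $t=\delta_{R+1}$ of the route. Every link now contains a cell that belongs to at most two links.

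Choose a box $[-L,L]^d$, $L\ge R$, that contains all working variables at, and the switches of all terms based at, sites within distance $2M_R$ of the cells. Freeze the spins outside the box. On each half-plane they are set to $+1$ if the term switched by that half-plane is in the blueprint, and to $-1$ otherwise. The remaining ones are set to $+1$.

A state $\zeta$ consists of the spins in the box and the rotors. Let $H_R(\zeta)$ be the sum of the rotor energies and of the terms of \eqref{eq:H} that involve the box, and let $\pi\propto e^{-H_R}$. In the \emph{driven chain} the spins flip at the heat bath rates for $H_R$, and each rotor jumps from $\vartheta$ to $\vartheta\pm s$ at rate
\[
\min\{1,\pi(\zeta')/\pi(\zeta)\}\,e^{\pm t/(2q)},
\]
where $\zeta'$ is the state after the jump. This chain is finite and irreducible. Write its stationary law as $\nu_R=f^2\pi$ with $f>0$.

The \emph{phase} $\psi_V\in\RR/\ZZ$ of a cell of species $i$ is
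\[
\psi_V=\frac{s(V)}{2\pi}\arg\sum_{x\in\partial V}\exp\big(2\pi\sqrt{-1}\,h_i(x)/q\big),
\]
with $\arg0=0$. The phase of a rotor is $s\vartheta/q$. The \emph{twist} $\tau_\ell\in(-\frac12,\frac12]$ of a link $\ell$ is the representative of
\[
\text{(phase of the inner cell)}-\text{(sum of the phases of the outer members)}.
\]
We let $\varphi$ be the phase of the cell at the root. This is a local function which does not depend on $R$.

Let $F(\zeta,\zeta')$ be $\nu_R(\zeta)$ times the rate of the jump from $\zeta$ to $\zeta'$, and set
\begin{equation}\label{eq:D}
\cld=\sum_{\zeta,\zeta'}\Big(\sqrt{F(\zeta,\zeta')}-\sqrt{F(\zeta',\zeta)}\Big)^2 .
\end{equation}
Denote by $\xi$ the collection of all spins that are not digits of working variables. Let $\|g\|_\xi^2$ be the sum of $\pi(\zeta)g(\zeta)^2$ over the states with the given $\xi$. For a working variable or rotor $y$, let $\cld_y(\xi)$ be the part of the sum \eqref{eq:D} that comes from jumps of $y$ with the given $\xi$.

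For a working variable $y$, let $\nabla_yf(\zeta)$ be the largest absolute change in $f$ that can be caused by changing $y$. Any such change is made of at most $r$ spin flips, each of which changes $H_R$ by a bounded amount. Hence
\begin{equation}\label{eq:grad}
\|\nabla_yf\|_\xi^2\le\kappa\,\cld_y(\xi).
\end{equation}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We will show that $\nu_R(\omega_\varphi)$ is bounded below by a positive constant, and then let $R\to\infty$. All estimates in this section are uniform in $R$.

\subsection{Stability of the pattern}\label{sec:stab}

Call $x\in\ZZ^k$ an \emph{error} if the switch of some term based at $x$ differs from the frozen value on its half-plane. A \emph{cluster} is a connected component of the set of sites within distance one of an error. Given $\xi$, the energy of the working variables and rotors is
\begin{equation}\label{eq:decomp}
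\text{(blueprint and rotor energies)}+\sum_{C}H_C .
\end{equation}
Here $C$ runs over the clusters, and $H_C$ is the sum of the wrongly present terms based in $C$ minus the sum of the wrongly absent ones. The function $H_C$ depends only on the working variables at sites of $C$, and it is unchanged when a neutral vector is added to them. Moreover $|H_C|\le a|C|$, where $a=TKq$.

Let $\theta=1/(100a)$ and $\theta'=3^{-k}\theta/2$. A cell of scale $M$ is \emph{clean} if every connected set $\Lambda\subset\ZZ^k$ that meets the cell and has $|\Lambda|\ge M$ contains at most $\theta'|\Lambda|$ errors.

\begin{lemma}\label{lem:clean}
If $J$ is sufficiently large, then $\nu_R(V\text{ is not clean})\le e^{-20KqM}$ for every cell $V$ of scale $M$. Consequently $\nu_R(\text{all cells are clean})\ge\frac12$.
\end{lemma}

\begin{proof}
Multiply the spins of each half-plane by its frozen value. They then follow the heat bath dynamics of the planar Ising model on $[-L,L]\times[0,L]$ with plus boundary condition on three sides. On the row $z=0$ there is an additional field, which depends on the slab and is at least $-a$. By the standard monotone coupling, these spins dominate the system in which the field is exactly $-a$, if the latter starts from all minus. In that system the half-planes evolve independently. Letting time tend to infinity, we see that under $\nu_R$ they dominate independent Ising measures with boundary field $-a$.

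Consider one such measure. If the spin at $(0,0)$ is $-1$, it is enclosed by a dual path with both ends on $z=-\frac12$, which has minus spins along its inner side and plus spins along its outer side. There are at most $n3^n$ possible paths of length $n$, and each encloses at most $n$ sites of the row $z=0$. Reversing the enclosed spins lowers the energy by at least $2(J-a)n$. So the probability of a minus spin at $(0,0)$ is at most $\epsilon=\sum_{n\ge1}n3^ne^{-2(J-a)n}$, which tends to $0$ as $J\to\infty$.

Distinct switches lie in distinct half-planes. The set of errors is therefore dominated by an i.i.d.\ set of density $T\epsilon$. At most $(e3^k)^n$ connected sets of size $n$ contain a given site, and so
\[
\nu_R(V\text{ is not clean})\le M^2\sum_{n\ge M}\big(2e3^k(T\epsilon)^{\theta'}\big)^n .
\]
This gives the first claim for large $J$. The second follows because there are at most $e^{18KP_n}$ cells of stage $n$, by \eqref{eq:sizes} and Lemma \ref{lem:geom}.
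\end{proof}

We fix such a $J$. Let $C$ be a cluster that meets a cell $V$. Its \emph{shadow} is its image under the Euclidean nearest point projection onto $V$. The shadow is connected, contains $C\cap V$, and has at most $|C|$ sites. We call $C$ a \emph{boundary cluster} of $V$ if it meets $\partial V$ or another cell, and an \emph{interior cluster} of $V$ otherwise.

\begin{lemma}\label{lem:clusters}
Let $V$ be a clean cell of scale $M$.
\begin{enumerate}
\item[(i)] If $\Gamma\subset V$ is connected and $|\Gamma|\ge M$, then the clusters that meet $V$ and whose shadows meet $\Gamma$ have total size at most $\theta|\Gamma|$.
\item[(ii)] If a cluster meets $V$, then all the cells that it meets have a common joint.
\item[(iii)] The boundary clusters of $V$ have total size at most $4\theta M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $n$ be the total size in (i). The union of $\Gamma$, these clusters and their shadows is connected, has at most $|\Gamma|+2n$ sites, and contains at least $3^{-k}n$ errors. Thus $n\le\frac\theta2(|\Gamma|+2n)$, which gives (i).

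Taking $\Gamma$ to be a line, we see that a cluster meeting $V$ has at most $\theta M$ sites. By Lemma \ref{lem:geom}, each cell it meets shares a joint with $V$, and so has scale at least $M/2$. By the same lemma any two of these cells share a joint. Since the routes form a tree, (ii) follows.

If a cluster $C$ meets $V$ and another cell, then $C\cap V$ is within distance $|C|$ of the side of $V$ next to their common joint. So every boundary cluster $C$ can be joined to $\partial V$ by adding at most $|C|$ sites. The argument for (i), with $\Gamma=\partial V$, now gives (iii).
\end{proof}

\subsection{Estimates for a single cell}\label{sec:cell}

In this section $V$ is a cell of scale $M$, and $h(x)$ denotes its cell variable at $x$. For a $\xi$ such that $V$ is clean, the \emph{block} $B(V)$ consists of the cell variables of $V$ and the spare variables at sites of its interior clusters. Blocks of distinct cells are disjoint. Let $\pi_V$ be the conditional law of $B(V)$ under $\pi$, given $\xi$ and all other variables. The estimates below hold for every value of the conditioning for which $V$ is clean.

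By \eqref{eq:decomp}, $\pi_V\propto e^{-H_V-U}$. Here $H_V$ is the sum of the bond terms of $V$ and of the $H_C$ for interior clusters, while $U$ is the sum of the links of $V$ and of the $H_C$ for boundary clusters. By Lemma \ref{lem:clusters}(iii), the boundary clusters contribute an oscillation of at most $8a\theta M\le M/10$. Each link has oscillation at most $qM/4$. Thus $U$ has oscillation at most $qM$.

Say that $V$ is \emph{flat} if there is $b\in\ZZ_q$ such that $|h(x)-b|\le\eta q$ for all but at most $\eta M$ sites $x\in\partial V$. In that case the average of $\exp(2\pi\sqrt{-1}\,h(x)/q)$ over $\partial V$ is within $8\eta$ of $\exp(2\pi\sqrt{-1}\,b/q)$. Therefore, for a flat cell:
\begin{enumerate}
\item[(F1)] for all but $\eta M$ sites $x\in\partial V$, $s(V)h(x)/q$ is within $3\eta$ of $\psi_V$;
\item[(F2)] a change of one variable moves $\psi_V$ by less than $1/10$.
\end{enumerate}
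A rotor is always regarded as flat.

\begin{lemma}\label{lem:flat}
$\pi_V(V\text{ is not flat})\le e^{-qM}$.
\end{lemma}

\begin{proof}
It suffices to prove the bound $e^{-2qM}$ for the measure $\rho\propto e^{-H_V}$.

Let $X\subset V$ consist of $\partial V$, the shadows of the interior clusters, and the endpoints of all bonds along which $h$ is not constant. Let $\Gamma$ be the connected component of $X$ that contains $\partial V$. Keep the increments of $h$ along bonds with both ends in $\Gamma$, and replace all others by zero. On a unit square that meets $\Gamma$ no increment has changed, and on any other unit square all the new increments vanish. So the new increments sum to zero around every unit square. They are therefore the increments of a unique $h':V\to\ZZ_q$ that vanishes at a fixed corner. The function $h-h'$ is constant on $\partial V$, and $h'$ is constant on each shadow that is not contained in $\Gamma$.

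Let $E=\sum|h'(x)-h'(x')|$, the sum being over the bonds of $V$. By Lemma \ref{lem:clusters}(i), $|\Gamma|\le4M+2E+\theta|\Gamma|$. Hence $|\Gamma|\le5M+3E$.

Fix a possible value of $(\Gamma,h')$. Subtract $h'$ from the cell variables. For each interior cluster whose shadow is not contained in $\Gamma$, shift its spare variables so that the total change on the cluster is a neutral vector. This map is a translation, and so it is injective. It lowers the bond energy by $KE$. It changes only those $H_C$ whose shadows lie in $\Gamma$, and these by a total of at most $2a\theta|\Gamma|=|\Gamma|/50$. So the given value of $(\Gamma,h')$ has $\rho$-probability at most $e^{-KE+|\Gamma|/50}$.

There are at most $22^n$ choices of $\Gamma$ with $n$ sites. Such a $\Gamma$ contains at most $2n$ bonds, so there are at most $e^E(\sum_{j\in\ZZ}e^{-|j|})^{2n}\le e^E5^n$ choices of $h'$ with a given $E$. Summing over $n\le5M+3j$, we get
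\begin{equation}\label{eq:peierls}
\rho(E=j)\le e^{25M+16j-Kj}\le e^{-(K-41)j},\qquad j\ge M .
\end{equation}

Now suppose that $V$ is not flat. Averaging over $b\in\ZZ_q$, we find $b$ and a set $S\subset\partial V$ with $|S|\ge\eta M$ on which $|h-b|\le\eta q/2$. There is also a set $S'\subset\partial V$ with $|S'|\ge\eta M$ on which $|h-b|>\eta q$. By Lemma \ref{lem:cut}, $S$ and $S'$ are joined by at least $\eta M/2$ edge disjoint paths in $V$. Along each of them $h'$ changes by at least $\eta q/2$. Thus $E\ge\eta^2qM/4\ge M$. By \eqref{eq:peierls} this has probability at most $e^{-K\eta^2qM/8}=e^{-2qM}$.
\end{proof}

The next lemma shows that a link between flat cells is rarely close to slipping.

\begin{lemma}\label{lem:twist}
Suppose that $V$ belongs to at most two links, and let $\ell$ be one of them. Let $\Xi$ be the event that all members of the links of $V$ are flat and $|\tau_\ell|\ge\frac25$. Then $\pi_V(\Xi)\le e^{-qM/25}$.
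\end{lemma}

\begin{proof}
A link of $V$ has $M'\in\{M/2,M\}$ terms, and its cells have scale at most $2M$. If its members are flat and its twist is $\tau$, then by (F1) its energy is within $11\eta qM$ of $qM'(|\tau|-\frac14)^+$.

For $j\in\ZZ_q$, rotate the block by adding $j$ to the cell variables and completing this to a neutral shift on each interior cluster. This preserves $H_V$ and flatness. If $V$ has two links, it is inner in one and outer in the other, and so the sum of the two twists is preserved modulo one. Hence, for each configuration in $\Xi$, some rotation makes each twist at most $\frac14+\frac1q$ in absolute value. The same is clear if $V$ has one link. This rotation lowers $U$ by at least
\[
\Big(\frac{3}{40}-11\eta\Big)qM-2(M+11\eta qM)-\frac M{10}\ge\frac{qM}{20}.
\]
The resulting map on $\Xi$ is at most $q$ to one. So $\pi_V(\Xi)\le qe^{-qM/20}\le e^{-qM/25}$.
\end{proof}

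We now transfer such bounds from $\pi$ to $\nu_R$. Let $\cld_V$ be the sum of $\cld_y(\xi)$ over all $\xi$ for which $V$ is clean and all $y\in B(V)$. Since the blocks are disjoint,
\begin{equation}\label{eq:sumD}
\sum_V\cld_V\le\cld .
\end{equation}

\begin{lemma}\label{lem:transfer}
Let $\Xi$ be an event such that $\pi_V(\Xi)\le p$ whenever $V$ is clean. Then
\[
\nu_R(\Xi,\ V\text{ is clean})\le2p+e^{3KqM}\cld_V .
\]
\end{lemma}

\begin{proof}
List the cell variables line by line, and insert the spare variables of each interior cluster immediately after the first cell variable in that cluster. This gives an ordering $y_1,\dots,y_n$ of $B(V)$ with $n\le2M^2$.

Consider the terms of $H_V+U$ that involve both $\{y_1,\dots,y_j\}$ and $\{y_{j+1},\dots,y_n\}$. These are at most $M+1$ bond terms, together with some $H_C$ for which $C$ is a boundary cluster or the shadow of $C$ meets the current line. (Each term of a link involves only one variable of the block.) By Lemma \ref{lem:clusters}, their oscillations sum to at most $KqM$.

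Take two independent samples from $\pi_V$, and turn the first into the second by replacing $y_1,y_2,\dots$ in order. Exchanging the first $j$ variables between the two samples changes their total energy by at most $2KqM$. So each intermediate configuration has density at most $e^{2KqM}$ with respect to $\pi_V$. By the Cauchy--Schwarz inequality,
\[
\operatorname{Var}_{\pi_V}(f)\le M^2e^{2KqM}\sum_{y\in B(V)}\pi_V\big((\nabla_yf)^2\big).
\]
Also $\pi_V(f^21_\Xi)\le2p\,\pi_V(f^2)+2\operatorname{Var}_{\pi_V}(f)$. Integrate this against $\pi$ over the event that $V$ is clean, and use \eqref{eq:grad}.
\end{proof}

\subsection{Entropy production and losses}\label{sec:ent}

We first show that the torques on the rotors keep the chain away from detailed balance, uniformly in $R$.

\begin{lemma}\label{lem:lower}
$\cld\ge\delta^2e^{-7\gamma P_0}$.
\end{lemma}

\begin{proof}
Fix $\xi$ such that all cells are clean.

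\emph{A random symmetry.} Select a random subtree $\clt$ as follows. Select the root edge. Whenever the edge leading to a unit is selected, select all edges leaving its forks. From each of its teeth, select the path to one of the $A_n$ outputs beyond that tooth, chosen uniformly and independently. Cells and rotors are selected with their routes. A cell of stage $n$ is selected with probability at most $p_n$. Exactly $\prod_{j\le R}G_j$ rotors are selected, and their torques sum to $\delta$.

Add to each cell variable of a selected cell, and to each selected rotor, its sign. This leaves all bond terms unchanged. At a joint which is not an adder, all members receive the same shift and the cells have the same species. At an adder the three species receive shifts that sum to zero. So all links are unchanged. By Lemma \ref{lem:clusters}(ii) and the same two observations, the shifts of the cell variables in any cluster agree with a single neutral vector. For each cluster that meets a selected cell, shift its spare variables by such a vector. By \eqref{eq:decomp}, the resulting translation $S_\clt$ preserves $\pi$.

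\emph{A path to the symmetry.} We carry out $S_\clt$ one variable at a time. Treat the selected cells in depth first order, entering a tooth first at every fork. Within a cell, go line by line. Shift the spare variables of a cluster immediately after the first shift of a cell variable in that cluster. Shift a rotor immediately after its cell, and count this step with that cell. Let $\zeta=\zeta_0,\zeta_1,\dots,\zeta_I=S_\clt\zeta$ be the resulting path. Each $\zeta_j$ is a translate of $\zeta$ by a vector that depends only on $\xi$ and $\clt$.

Suppose that a cell $V$ of stage $n$ is being treated. Call a joint \emph{open} if it is a joint of $V$, or a fork at which one branch is being treated and the other is waiting. There is at most one such fork in each stage $i\le n$. A term of \eqref{eq:decomp} can differ from its initial value only if it is of one of the following kinds:
\begin{itemize}
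\item one of at most $M_n+1$ bond terms of $V$, each changed by at most $K$;
\item an $H_C$ whose shadow on $V$ meets the current line;
\item a link term at an open joint, or an $H_C$ for a boundary cluster of a cell at such a joint.
\end{itemize}
By Lemma \ref{lem:clusters}, the second kind contributes at most $M_n$. The third contributes at most $5M_n$ for each joint of $V$ and $5M_i$ for an open fork of stage $i$. Thus
\begin{equation}\label{eq:barrier}
|H_R(\zeta_j)-H_R(\zeta)|\le\Delta_n:=2K\sum_{i\le n}M_i\le\frac{18K^2P_n}{\gamma q}\le\frac{\gamma P_n}2 .
\end{equation}

\emph{The estimate.} Let $a_j=t/(2q)$ if step $j$ moves a rotor, and $a_j=0$ otherwise. Then $\sum_ja_j=\delta/(2q)$, and
\[
f(S_\clt\zeta)-e^{\delta/(2q)}f(\zeta)=\sum_{j=1}^Ie^{a_{j+1}+\dots+a_I}\big[f(\zeta_j)-e^{a_j}f(\zeta_{j-1})\big].
\]
Since $\|f\circ S_\clt\|_\xi=\|f\|_\xi$, the left side has norm at least $\frac\delta{2q}\|f\|_\xi$.

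For a jump $\zeta\to\zeta'$ that adds $s$ to a rotor,
\[
\big(\sqrt{F(\zeta,\zeta')}-\sqrt{F(\zeta',\zeta)}\big)^2=\min\{\pi(\zeta),\pi(\zeta')\}\,e^{-t/(2q)}\big[f(\zeta')-e^{t/(2q)}f(\zeta)\big]^2,
\]
and $\pi(\zeta')\ge e^{-M_R}\pi(\zeta)$. Combine this with \eqref{eq:grad} and \eqref{eq:barrier}. If step $j$ changes $y$ while a cell of stage $n$ is being treated, we obtain
\[
\|f(\zeta_j)-e^{a_j}f(\zeta_{j-1})\|_\xi^2\le\kappa e^{\Delta_n+M_n}\cld_y(\xi)\le e^{\gamma P_n}\cld_y(\xi).
\]

Let $Y(V)$ consist of the cell variables of $V$, the spare variables of the clusters meeting $V$, and the rotor attached to $V$, if there is one. For $V$ of stage $n=n(V)$ we have $|Y(V)|\le2M_n^2$, and each $y$ lies in at most three of these sets. Take norms in the telescoping sum and average over $\clt$ to get
\[
\frac\delta{2q}\|f\|_\xi\le2\sum_V\sum_{y\in Y(V)}p_{n(V)}\,e^{\gamma P_{n(V)}/2}\,\cld_y(\xi)^{1/2}.
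\]
By Lemma \ref{lem:geom} and \eqref{eq:Z},
\[
\sum_V|Y(V)|\,p_{n(V)}^2e^{\gamma P_{n(V)}}\le\sum_nZ_n^{-1}e^{6\gamma P_n}\le\sum_ne^{10\gamma P_0-4\gamma P_n}\le2e^{6\gamma P_0}.
\]
The Cauchy--Schwarz inequality now gives $\delta^2\|f\|_\xi^2\le\kappa e^{6\gamma P_0}\sum_y\cld_y(\xi)$. Note that $\|f\|_\xi^2=\nu_R(\xi)$. Sum over the $\xi$ for which all cells are clean, and use Lemma \ref{lem:clean}.
\end{proof}

Next we estimate the losses. For a jump $\zeta\to\zeta'$ define the \emph{slip} of a link $\ell$ by
\[
b_\ell(\zeta,\zeta')=D\psi_{\rm inner}(\zeta,\zeta')-\sum D\psi_{\rm outer}(\zeta,\zeta')-\big[\tau_\ell(\zeta')-\tau_\ell(\zeta)\big],
\]
where the sum is over the outer members of $\ell$. Let $t_\ell$ be the common torque of these outer members, and set $\clb=\sum_\ell t_\ell b_\ell$. The function $\clb$ is antisymmetric.

\begin{lemma}\label{lem:loss}
$\sum_{\zeta,\zeta'}F(\zeta,\zeta')\,\clb(\zeta,\zeta')^2\le\cld$.
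\end{lemma}

\begin{proof}
Call $\ell$ \emph{good} if its members are flat and $|\tau_\ell|<\frac25$, and \emph{bad} otherwise. By (F2), $b_\ell(\zeta,\zeta')=0$ if $\ell$ is good in $\zeta$. A jump changes at most one phase. So it affects at most three links, and always $|b_\ell|\le2$. Give a link the stage of its inner cell. For $\ell$ of stage $n$ we have $t_\ell\le\delta_n$, and the jumps that change a phase of $\ell$ have total rate at most $\kappa M_n^2$. Hence
\begin{equation}\label{eq:loss1}
\sum F\clb^2\le\kappa\sum_n\delta_n^2M_n^2\sum_{\ell\text{ of stage }n}\nu_R(\ell\text{ is bad}).
\end{equation}

For each $\ell$ choose a cell $V_\ell$ of $\ell$ that belongs to at most two links, and let $\mathcal N(\ell)$ be the set of cells of those links. This set has at most five cells, whose stages differ from $n$ by at most one. Each cell belongs to a bounded number of the sets $\mathcal N(\ell)$.

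If $\ell$ is bad, then some cell of $\mathcal N(\ell)$ is not clean, or some such cell is clean and not flat, or $V_\ell$ is clean and the event of Lemma \ref{lem:twist} occurs. By Lemmas \ref{lem:clean}, \ref{lem:flat}, \ref{lem:twist} and \ref{lem:transfer},
\[
\nu_R(\ell\text{ is bad})\le20e^{-39\gamma P_n}+2e^{7KP_n}\sum_{V\in\mathcal N(\ell)}\cld_V .
\]
Insert this in \eqref{eq:loss1}, and use Lemma \ref{lem:geom}, \eqref{eq:sizes}, \eqref{eq:Z} and \eqref{eq:sumD}. We get
\[
\sum F\clb^2\le\delta^2\sum_nZ_ne^{-34\gamma P_n}+\kappa\,\cld\,\sup_nM_n^2e^{-KP_n}\le\delta^2e^{-30\gamma P_0}+\frac\cld2 .
\]
By Lemma \ref{lem:lower}, the first term on the right is at most $\cld/2$.
\end{proof}

\subsection{Identification of the limit}\label{sec:limit}

The last two lemmas give the required bound on the speed of the root.

\begin{lemma}\label{lem:speed}
For every $R\ge1$, $\nu_R(\omega_\varphi)\ge\delta e^{-7\gamma P_0}$.
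\end{lemma}

\begin{proof}
Write $F'(\zeta,\zeta')=F(\zeta',\zeta)$. For an antisymmetric function $g$ on jumps, let
\[
\langle g\rangle=\sum Fg=\tfrac12\sum(F-F')g .
\]
By stationarity, $\langle g\rangle=0$ if $g$ is the increment of a function of the state.

Let $\cla$ be the sum of $t\,D\psi$ over the rotors. By the definition of the rates,
\[
\log\frac{F}{F'}(\zeta,\zeta')=\cla(\zeta,\zeta')+\log f(\zeta)^2-\log f(\zeta')^2 .
\]
Since $(x-y)\log(x/y)\ge4(\sqrt x-\sqrt y)^2$, it follows that
\[
\langle\cla\rangle=\tfrac12\sum(F-F')\log(F/F')\ge2\cld .
\]
Next, factor $F-F'=(\sqrt F-\sqrt{F'})(\sqrt F+\sqrt{F'})$. The Cauchy--Schwarz inequality and Lemma \ref{lem:loss} give
\[
|\langle\clb\rangle|\le\cld^{1/2}\Big(\sum F\clb^2\Big)^{1/2}\le\cld .
\]

For each cell $V$, the torques of the links in which $V$ is inner sum to $t(V)$. Every cell except the one at the root is outer in exactly one link, and that link has torque $t(V)$. So the phases of all these cells cancel in $\clb$, and
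\[
\clb(\zeta,\zeta')=\delta\,D\varphi(\zeta,\zeta')-\cla(\zeta,\zeta')-\sum_\ell t_\ell\big[\tau_\ell(\zeta')-\tau_\ell(\zeta)\big].
\]
Therefore $\delta\langle D\varphi\rangle=\langle\cla\rangle+\langle\clb\rangle\ge\cld$. No rotor is attached to the root cell, so its spins flip at the rates $c(s,\sigma)$ and $\langle D\varphi\rangle=\nu_R(\omega_\varphi)$. The result follows from Lemma \ref{lem:lower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Regard the law of the spins under $\nu_R$, including the frozen ones, as a measure on $\Omega$. Let $\nu$ be a weak limit point as $R\to\infty$.

Let $g$ be a local function. For large $R$, the spins on which $g$ depends lie in the box and do not enter any rotor energy, since $X_R\to\infty$. The generator of the driven chain then agrees with $\cll$ on $g$, and so $\nu_R(\cll g)=0$. As $\cll g$ is local, $\nu(\cll g)=0$. Thus $\nu$ satisfies \eqref{eq:stat} and is stationary.

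The function $\omega_\varphi$ is local as well, so Lemma \ref{lem:speed} gives $\nu(\omega_\varphi)>0$. By \eqref{eq:norot}, $\nu$ is not a Gibbs measure for $H$.
\end{proof}

\section{Proof of Theorem \ref{thm:rot}}\label{sec:rot}

The stationary distributions form a compact convex set, on which $\nu\mapsto\nu(\omega_\varphi)$ is continuous and affine. Its maximum $\bar\omega$ is positive by Section \ref{sec:limit}, and it is attained at an extreme point. The stationary process started from an extreme stationary distribution is ergodic. For this process, therefore, $t^{-1}\int_0^t\omega_\varphi(\sigma_{t'})\,dt'\to\bar\omega$ a.s. The difference
\[
\sum_{0<t'\le t}D\varphi(\sigma_{t'-},\sigma_{t'})-\int_0^t\omega_\varphi(\sigma_{t'})\,dt'
\]
is a martingale whose predictable quadratic variation is at most a constant times $t$. Hence it is $o(t)$ a.s., and the theorem follows. \hfill$\Box$

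\appendix
\section{Appendix}

\begin{lemma}\label{lem:cut}
Let $V$ be an $(M-1)\times M$ rectangle in the square lattice, $M\ge3$. Let $S$ and $S'$ be disjoint subsets of $\partial V$, each with at least $n$ sites, where $n\le M$. Then $S$ and $S'$ are joined by at least $n/2$ edge disjoint paths in $V$.
\end{lemma}

\begin{proof}
By Menger's theorem, it suffices to show that any two-coloring of $V$ with $S$ black and $S'$ white has at least $n/2$ edges whose endpoints differ in color. Let $j$ be the number of rows and columns that contain both colors. Each of them contains such an edge, so it is enough to show that $j\ge n/2$.

This is clear if $j\ge M-1$. Otherwise there is a monochromatic row and a monochromatic column. Then all monochromatic rows and columns have the same color, say white. Each site of $S$ is an endpoint of a row or a column, which must then contain both colors. Thus $n\le2j$.
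\end{proof}

\begin{thebibliography}{99}

\bibitem{BKMP} N. Berger, C. Kenyon, E. Mossel and Y. Peres (2005), Glauber dynamics on trees and hyperbolic graphs, \emph{Probab. Theory Related Fields} 131: 311--340.

\bibitem{BDV} D. A. Bignamini, F. C. De Vecchi and C. Villanueva Mariz (2026), Integration by parts and DLR equations for SPDEs on the whole line, arXiv:2611.14199.

\bibitem{EMZ} A. C. D. van Enter, J. Mi\c{e}kisz and M. Zahradn\'ik (1998), Nonperiodic long-range order for fast-decaying interactions at positive temperatures, \emph{J. Stat. Phys.} 90: 1441--1447.

\bibitem{Fr} J. Fritz (1982), Stationary measures of stochastic gradient systems, infinite lattice models, \emph{Z. Wahrsch. Verw. Gebiete} 59: 479--490.

\bibitem{Ga} P. G\'acs (2001), Reliable cellular automata with self-organization, \emph{J. Stat. Phys.} 103: 45--267; arXiv:math/0003117.

\bibitem{GaSl} T. Gallay and S. Slijep\v{c}evi\'c (2001), Energy flow in formally gradient partial differential equations on unbounded domains, \emph{J. Dynam. Differential Equations} 13: 757--789.

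\bibitem{Gl} R. J. Glauber (1963), Time-dependent statistics of the Ising model, \emph{J. Math. Phys.} 4: 294--307.

\bibitem{HiSh} Y. Higuchi and T. Shiga (1975), Some results on Markov processes of infinite lattice spin systems, \emph{J. Math. Kyoto Univ.} 15: 211--229.

\bibitem{Ho} R. Holley (1971), Free energy in a Markovian model of a lattice spin system, \emph{Comm. Math. Phys.} 23: 87--99.

\bibitem{HoSt} R. A. Holley and D. W. Stroock (1977), In one and two dimensions, every stationary measure for a stochastic Ising model is a Gibbs state, \emph{Comm. Math. Phys.} 55: 37--45.

\bibitem{JaKo} B. Jahnel and J. K\"oppl (2023), On the long-time behaviour of reversible interacting particle systems in one and two dimensions, arXiv:2303.10640.

\bibitem{JeSi} M. Jerrum and A. Sinclair (1989), Approximating the permanent, \emph{SIAM J. Comput.} 18: 1149--1178.

\bibitem{Ku} H. K\"unsch (1984), Non reversible stationary measures for infinite interacting particle systems, \emph{Z. Wahrsch. Verw. Gebiete} 66: 407--424.

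\bibitem{Li} T. M. Liggett (1985), \emph{Interacting Particle Systems}, Springer, New York.

\bibitem{Ly} T. Lyons (1983), A simple criterion for transience of a reversible Markov chain, \emph{Ann. Probab.} 11: 393--402.

\bibitem{Sc} J. Schnakenberg (1976), Network theory of microscopic and macroscopic behavior of master equation systems, \emph{Rev. Mod. Phys.} 48: 571--585.

\end{thebibliography}
\end{document}
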